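\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{On the uniqueness of $p$-energy on generalized Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\in(1,+\infty)$. We prove that the Menger sponge, its higher-dimensional analogs, and all planar generalized Sierpi\'nski carpets carry only one locally symmetric $p$-energy, up to a constant factor. Self-similarity, uniform convexity and a spectral gap are not assumed. On an arbitrary generalized Sierpi\'nski carpet, all locally symmetric $p$-energies are comparable, and up to a constant factor exactly one of them is infinitesimally Hilbertian.
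\end{abstract}

\section{Introduction}

Brownian motion on the Sierpi\'nski carpet was constructed by Barlow and Bass \cite{BB89} and by Kusuoka and Zhou \cite{KZ92}. The construction was extended to generalized carpets in all dimensions in \cite{BB99}. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT10} showed that the associated Dirichlet form is determined, up to a constant, by its invariance under local symmetries. Their theorem holds in every dimension, and self-similarity is one of its conclusions.

The corresponding non-linear objects are the $p$-energies. For $p$ above the Ahlfors regular conformal dimension, they were constructed on carpets by Shimizu \cite{Shi24} and Kigami \cite{Kig23}. The full range $p\in(1,+\infty)$ was reached by Murugan and Shimizu \cite{MS25} on the standard carpet, and by Murugan \cite{Mur26} on all generalized carpets. Yang \cite{Yan26} proved the conjecture of \cite{MS25} that the standard planar carpet has only one symmetric, self-similar, uniformly convex $p$-energy, up to a constant. Comparing this result with \cite{BBKT10} suggests the following problem.

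\vspace{5pt}
\noindent\textbf{Question}: Do the local symmetries of a generalized Sierpi\'nski carpet determine its $p$-energy up to a constant?
\vspace{5pt}

We prove that they do, for every $p$, on all planar carpets and on all monotone carpets with an odd subdivision number. The second class contains the Menger sponge and the standard carpets of every dimension; see Theorem \ref{thm_unique}. On the remaining carpets we obtain uniqueness among the energies satisfying a pointwise parallelogram law; see Theorem \ref{thm_hilbert}.

The proof in \cite{Yan26} uses low dimension twice. The spectral gap is obtained from crossings of planar paths. The index of the energy, that is, the dimension of its cotangent spaces, is shown to be one by a non-linear version of Hino's bound by the spectral dimension \cite{Hin13}. On the Menger sponge this bound does not give index one for any $p\ge1.3$. For $p=2$ the index is the martingale dimension of Brownian motion, and the results of \cite{Hin13,CM26} allow the values one and two. We show that the value is one.

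The proof has three parts. Averaging over folded copies of a function gives a Poincar\'e inequality with a universal constant. This makes it possible to run the subtraction argument of \cite{BBKT10} in each cotangent space. Finally, we prove index one by studying the flux of harmonic functions through the middle plane of a cell.

\section{Statement of main results}

Fix $p\in(1,+\infty)$ and put $p'=p/(p-1)$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the carpet and on $p$.

Let $D\ge2$, $l\ge3$, $S\subsetneq\{0,\dots,l-1\}^D$, $N=\#S$, and $F_i(x)=(x+i)/l$. Let $\cG$ be the symmetry group of $[0,1]^D$. The compact set $K=\bigcup_{i\in S}F_i(K)$ is a \emph{generalized Sierpi\'nski carpet} if the following hold.
\begin{itemize}
\item The set $\bigcup_{i\in S}F_i([0,1]^D)$ is connected and $\cG$-invariant.
\item Any $i,j\in S$ with $|i-j|_\infty=1$ are joined in $S$ by a nearest-neighbor path of length $|i-j|_1$.
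\item $(j,0,\dots,0)\in S$ for $0\le j<l$.
\end{itemize}
For $w\in W_n:=S^n$, put $F_w=F_{w_1}\circ\dots\circ F_{w_n}$ and call $K_w=F_w(K)$ a level-$n$ cell. Write $v\sim w$ if the cubes of $v,w\in W_n$ are distinct and share a face. By reflection and induction, the second condition holds at every level. Hence the level-$n$ cubes containing a given point are connected through common faces.

Let $m$ be the probability measure with $m(K_w)=N^{-|w|}$, let $f_A$ be the $m$-average of $f$ over $A$, and let $d_h=\log N/\log l$. The \emph{folding map} $\theta_n:K\to K$ is given by $\theta_n(x)_i=\operatorname{dist}(l^nx_i,2\mathbb Z)$. It preserves $m$, and
$$\theta_n\circ F_w\in\cG\quad(w\in W_n),\qquad \theta_j\circ\theta_n=\theta_{n+j}.$$

The layers of $S$ are the sets $S_j=\{i':(j,i')\in S\}$. We call $K$ \emph{monotone} if
$$S_0\supseteq S_1\supseteq\dots\supseteq S_{\lfloor(l-1)/2\rfloor}.$$
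Removing one central block gives a monotone carpet. So does taking $l=3$ and keeping the digits with at most $k$ coordinates equal to $1$, where $1\le k<D$. The Menger sponge is the case $D=3$, $k=1$.

\begin{definition}\label{def_E}
Let $\E:L^p(K;m)\to[0,+\infty]$, $\F=\{\E<+\infty\}$, $\cC=\F\cap C(K)$, and $\E_n(f)=N^{-n}\E(f\circ\theta_n)$. We call $\E$ a locally symmetric $p$-energy, and write $\E\in\mathfrak E$, if the following hold.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $\F$ is a linear space, $\E^{1/p}$ is a seminorm on $\F$ whose kernel is the space of constants, and $\E$ is lower semicontinuous on $L^p(K;m)$.
\item\label{E2} $\cC$ is dense in $C(K)$ and in $(\F,(\E(\cdot)+\|\cdot\|_p^p)^{1/p})$.
\item\label{E3} $\E(\varphi\circ f)\le\E(f)$ for every $1$-Lipschitz $\varphi:\R\to\R$.
\item\label{E4} For all $f\in C(K)$, $n\ge0$ and $\gamma\in\cG$,
$$\E_n(f\circ\gamma)=\E_n(f),\qquad \E(f)=\sum_{w\in W_n}\E_n(f\circ F_w).$$
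\end{enumerate}
We call $\E$ self-similar if $\E_n=\rho^n\E$ on $C(K)$ for some $\rho>0$ and all $n$.
\end{definition}

Condition \ref{E4} is modeled on \cite{BBKT10}. It says that the energy is a sum over cells, and that congruent cells are treated alike. On the standard carpet, $\mathfrak E$ contains all the energies of \cite[Definition 2.1]{Yan26}; their lower semicontinuity and Lipschitz contractivity are recorded in Sections 2 and 3 of that paper.

We use the following existence theorem.

\begin{theorem}[{\cite[Section 4]{Mur26}}]\label{thm_exist}
There exist $\rho>0$ and a functional $\E^{(c)}$ satisfying \ref{E1}--\ref{E3} which is comparable to
\begin{equation}\label{eq_sup}
\sup_{n\ge1}\rho^n\sum_{v,w\in W_n,\ v\sim w}|f_{K_v}-f_{K_w}|^p,
\end{equation}
and which satisfies $\E^{(c)}(f)=\rho\sum_{i\in S}\E^{(c)}(f\circ F_i)$ on its domain.
\end{theorem}

\begin{remark}
After averaging over $\cG$, $\E^{(c)}$ is a self-similar element of $\mathfrak E$. The only point to check is that a continuous $f$ has finite energy if all $f\circ F_i$ do. The terms of \eqref{eq_sup} which cross a face between two level-$1$ cells have the form $\rho^n\sum_w|g_{K_w}|^p$. Here $g$ is a continuous function of finite energy vanishing on $\{x_1=1\}$, and $K_w$ runs over the level-$(n-1)$ cells on that face. By self-similarity, it suffices to show $|g_K|^p\lesssim\E^{(c)}(g)$ for such $g$. By \ref{E3} we may assume that $g$ vanishes near the face. Then $(g\circ\theta_1)1_{\{x_1\le1/l\}}$ has no crossing terms for large $n$. Its energy is therefore finite, and so $\lesssim\E^{(c)}(g)$. The term $n=1$ of \eqref{eq_sup} gives the claim.
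\end{remark}

Put $\beta_p=\log(N\rho)/\log l$. Lemma \ref{lem_chi} below gives $\beta_p\ge p$. Our main result is the following.

\begin{theorem}\label{thm_unique}
Assume one of the following conditions.
\begin{enumerate}[label=(\roman*)]
\item\label{case1} $pd_h<2\beta_p$. This holds for every $p$ if $D=2$.
\item\label{case2} $K$ is monotone and $l$ is odd.
\end{enumerate}
Then $\mathfrak E=\{c\E^{(c)}:c>0\}$.
\end{theorem}

For the Menger sponge, Lemma \ref{lem_chi} gives $\rho\le3^{p-1}/4$. So \ref{case1} fails for $p\ge1.3$, while \ref{case2} applies for all $p$.

Let $\E\in\mathfrak E$ and $f\in\cC$. By \eqref{eq_sum} below, the masses $\E_{|w|}(f\circ F_w)$ on cylinders define a measure on $S^{\mathbb N}$. Its image in $K$ is the \emph{energy measure} $\Gamma(f)$. Each $\Gamma(\cdot)(A)^{1/p}$ is a seminorm, and $\Gamma$ extends to $\F$ by continuity. We call $\E$ \emph{(infinitesimally) Hilbertian} if, for all $f,g\in\F$ and $\mu=\Gamma(f)+\Gamma(g)$, the functions $q(\cdot)=(\mathrm d\Gamma(\cdot)/\mathrm d\mu)^{2/p}$ satisfy
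$$q(f+g)+q(f-g)=2q(f)+2q(g)\quad\mu\text{-a.e.}$$
For $p=2$, this means that $\E$ is a quadratic form.

\begin{theorem}\label{thm_hilbert}
On every generalized Sierpi\'nski carpet, $\mathfrak E$ has a Hilbertian element. It is unique up to a constant factor, and it is self-similar.
\end{theorem}

Both theorems rest on a comparison whose constant does not depend on the energies.

\begin{proposition}\label{prop_compare}
There exists $C=C(K,p)$ such that for any $\E,\E'\in\mathfrak E$ there is $a>0$ with $C^{-1}a\E\le\E'\le Ca\E$. The common domain $\F$ is a separable reflexive Banach space.
\end{proposition}

\begin{remark}
We do not know whether Theorem \ref{thm_unique} holds for every generalized carpet. It would follow from index one. For $p=2$, whether every generalized carpet has index one is an open question in \cite{EM26}, and Theorem \ref{thm_index} settles it under \ref{case2}. Any proof must use the holes: on the full cube, $\int\|\nabla f\|^p\dd x$ satisfies \ref{E1}--\ref{E4} for every $\cG$-invariant norm.
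\end{remark}

Section \ref{sec_compare} proves Proposition \ref{prop_compare}. Section \ref{sec_diff} introduces differentials, and Section \ref{sec_harm} constructs harmonic blowups. Section \ref{sec_index} proves index one. Section \ref{sec_final} completes the proofs of the two theorems.

\section{Proof of Proposition \ref{prop_compare}}\label{sec_compare}

Let $\E\in\mathfrak E$. Put $L_t=K\cap\{x_1=t\}$ and $r(x)=(1-x_1,x_2,\dots,x_D)$. Each $\E_n$ satisfies \ref{E1} and \ref{E3}. Applying \ref{E4} to $f\circ\theta_n$ gives
\begin{equation}\label{eq_sum}
\E_n(f)=\sum_{w\in W_j}\E_{n+j}(f\circ F_w),\qquad f\in C(K).
\end{equation}
If $H$ is a half-space and $g\in C(K)$ vanishes on $\partial H$, then
\begin{equation}\label{eq_half}
\E_n(g1_H)\le\E_n(g).
\end{equation}
Indeed, let $g_\varepsilon=\operatorname{sgn}(g)(|g|-\varepsilon)_+$. On each sufficiently small cell, $g_\varepsilon1_H$ equals $g_\varepsilon$ or $0$. Now use \eqref{eq_sum}, \ref{E3} and lower semicontinuity.

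Call $u\in C(K)$ \emph{admissible} if $u=0$ on $L_0$ and $u=1$ on $L_1$. Let $\chi_n$ be the infimum of $\E_n$ over admissible functions. By truncating and averaging, we may restrict the infimum to \emph{symmetric} functions, meaning that $0\le u\le1$ and that $u$ is invariant under the elements of $\cG$ which preserve $x_1$.

Let $R=\#\bigcap_jS_j\ge1$. Each $i'\in\bigcap_jS_j$ determines a \emph{complete row} of cells $K_{(j,i')}$, $0\le j<l$.

\begin{lemma}\label{lem_chi}
We have $0<\chi_n<+\infty$ and $l^pN^{-1}\chi_n\le\chi_{n+1}\le l^{p-1}R^{-1}\chi_n$.
\end{lemma}

\begin{proof}
If $u$ is symmetric and admissible, then the function equal to $(i_1+u\circ F_i^{-1})/l$ on each $K_i$ is admissible. This gives the lower bound.

For admissible $u$ and a complete row, let $g=\sum_ju\circ F_{(j,i')}$. The sum defining $g\circ r-g$ telescopes to $1$ on $L_0$, so $(1+g-g\circ r)/2$ is admissible. Thus
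$$\chi_{n+1}\le l^{p-1}\sum_j\E_{n+1}(u\circ F_{(j,i')}).$$
Summing over the rows gives the upper bound. Finiteness follows, since $\chi_0<+\infty$ by \ref{E2} and \ref{E3}.

If some $\chi_n$ vanishes, then so does $\chi_1$. Placing symmetric admissible functions in the cells with $i_1=1$, we obtain $f_k:K\to[0,1]$ with $\E(f_k)\to0$, $f_k=0$ on $\{x_1\le1/l\}$, and $f_k=1$ on $\{x_1\ge2/l\}$. A weak limit in $L^p$ is non-constant. It has zero energy by convexity and lower semicontinuity, which contradicts \ref{E1}.
\end{proof}

The next lemma compares an average over $K$ with an average over a face. Murugan \cite{Mur26} proved such an estimate for graph energies by a recursive argument with flows. We use an averaging argument, in the spirit of the folding arguments of \cite{BB99,BK13}, which applies to every element of $\mathfrak E$.

\begin{lemma}\label{lem_trace}
For each $n$ there is a probability measure $\omega$ on $L_0$ such that, for all $f\in C(K)$,
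\begin{equation}\label{eq_omega}
\Big|\int(f-f\circ r)\dd\omega\Big|^p\le\frac{\E_n(f)}{\chi_n},\qquad
\Big|f_K-\int f\dd\omega\Big|^p\lesssim\frac{\E_n(f)}{\chi_n}.
\end{equation}
\end{lemma}

\begin{proof}
If $f-f\circ r>1$ on $L_0$, then a truncation of $(1-f+f\circ r)/2$ is admissible. So the convex set $\{(f-f\circ r)|_{L_0}:\E_n(f)<\chi_n\}$ misses the open convex set $\{\varphi\in C(L_0):\varphi>1\}$. The Hahn--Banach theorem gives a separating measure, which must be positive. Normalizing it gives $\omega$ and the first estimate.

For $x\in L_0$, put $A_0(x)=f(x)$. For $j\ge1$, let $A_j(x)$ be the average of $f(F_w\gamma\theta_jx)$ over $w\in W_j$ and $\gamma\in\cG$. Then $A_j\to f_K$ uniformly.

Fix $j\ge0$. Put $y=\theta_{j+1}x\in L_0$ and $O(y)=\{F_i\gamma y:i\in S,\gamma\in\cG\}$. This set is $\cG$-invariant and contains $\theta_jx$. Hence
$$|A_{j+1}(x)-A_j(x)|\le N^{-j}\sum_{w\in W_j}\operatorname*{osc}_{O(y)}(f\circ F_w).$$
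The group $\cG$ is generated by $r$ and the transpositions of $x_1$ with $x_c$, $2\le c\le D$. For each of these generators $s$, define on $K$
$$G_s(z)=N^{-j}\sum_{w\in W_j}\sum_{i\in S}\sum_{\gamma\in\cG}|f(F_{wi}\gamma z)-f(F_{wi}\gamma sz)|.$$
Since $y$ lies on a face, $F_i\cG y$ meets $F_{i'}\cG y$ whenever $i\sim i'$. Chaining through $O(y)$ therefore gives
\begin{equation}\label{eq_chain}
|A_{j+1}(x)-A_j(x)|\le\sum_sG_s(\theta_{j+1}x).
\end{equation}
By \ref{E3}, the triangle and Jensen inequalities, and \eqref{eq_sum},
$$\E_{n+j+1}(G_s)\lesssim N^{-j}\E_n(f).$$

Let $H_s$ be $\{z_1\le1/2\}$ if $s=r$, and $\{z_1\le z_c\}$ otherwise. Then $G_s$ vanishes on $\partial H_s$. The function $G_s1_{H_s}$ equals $G_s$ on $L_0$ and $0$ on $L_1$. Thus
$$g_s=\big((G_s1_{H_s})\circ\theta_{j+1}\big)1_{\{x_1\le l^{-j-1}\}}$$
is continuous and vanishes on $L_1$. It is carried by $(\#S_0)^{j+1}\le(N/2)^{j+1}$ cells of level $j+1$. So \eqref{eq_sum} and \eqref{eq_half} give $\E_n(g_s)\lesssim2^{-j}\E_n(f)$. Applying the first estimate to $g_s$ and using \eqref{eq_chain},
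$$\int|A_{j+1}-A_j|\dd\omega\lesssim\big(2^{-j}\E_n(f)/\chi_n\big)^{1/p}.$$
Summing over $j$ proves the second estimate.
\end{proof}

If $v\sim w$ in $W_j$, then $F_v\gamma=F_w\gamma'$ on $L_0$ for some $\gamma,\gamma'\in\cG$. So Lemma \ref{lem_trace} gives, for $f\in C(K)$,
\begin{equation}\label{eq_nb}
\chi_{n+j}|f_{K_v}-f_{K_w}|^p\lesssim\E_{n+j}(f\circ F_v)+\E_{n+j}(f\circ F_w).
\end{equation}
Let $M_jf$ equal $f_{K_w}$ on each level-$j$ cell. By \eqref{eq_nb} and Lemma \ref{lem_chi}, we have $\|M_{j+1}f-M_jf\|_p^p\lesssim l^{-jp}\E_n(f)/\chi_n$. Summation gives
\begin{equation}\label{eq_PI}
\chi_n\|f-f_K\|_p^p\lesssim\E_n(f).
\end{equation}

Next we use multilinear interpolation, as in \cite[Section 6]{Yan26}. Take a symmetric admissible $u$ with $\E_n(u)\le2\chi_n$, and let $u_c$ be $u$ with $x_1$ and $x_c$ exchanged. For $a\in\{0,1\}^D$, put
$$\psi_a=\prod_{c:a_c=1}u_c\prod_{c:a_c=0}(1-u_c).$$
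Then $\sum_a\psi_a=1$. Also $\E_n(\psi_a)\lesssim\chi_n$, by \ref{E3} and the identity $4fg=(f+g)^2-(f-g)^2$.

Given values $b$ at the vertices of the level-$n$ cubes, their \emph{interpolant} equals $\sum_ab(F_wa)\psi_a\circ F_w^{-1}$ on $K_w$. It is continuous because $u$ is symmetric. Let $P_nf$ be the interpolant for which $b(z)$ is the mean of $f_{K_w}$ over the level-$n$ cells containing $z$. For $w\in W_n$,
\begin{equation}\label{eq_P}
\chi_n^{-1}\E_n((P_nf)\circ F_w)+\sup_{K_w}|P_nf-f_{K_w}|^p\lesssim\sum|f_{K_v}-f_{K_{v'}}|^p,
\end{equation}
where the sum is over the pairs $v\sim v'$ of cells touching $K_w$. The operators $P_n$ are uniformly bounded on $L^p$ and converge to the identity on $C(K)$. Hence $P_nf\to f$ in $L^p$ for all $f\in L^p$.

\begin{proof}[Proof of Proposition \ref{prop_compare}]
Let
$$J_n(f)=N^{2n}\sum_{\substack{v,w\in W_n\\v=w\text{ or }v\sim w}}\int_{K_v}\int_{K_w}|f(x)-f(y)|^p\dd m(x)\dd m(y).$$
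For every $f\in L^p$,
\begin{equation}\label{eq_J}
\sup_n\chi_nJ_n(f)\lesssim\E(f)\lesssim\liminf_n\chi_nJ_n(f).
\end{equation}
The first bound follows from \eqref{eq_nb}, \eqref{eq_PI} and \ref{E2}. The second follows from \eqref{eq_P} and lower semicontinuity.

Let $\chi_n'$ correspond to $\E'$, and put $a=\liminf_n\chi_n'/\chi_n$. Then \eqref{eq_J} gives $\E'\lesssim a\E$ on $\F$, and $a\E\lesssim\E'$. Both domains contain non-constant functions, so $0<a<+\infty$.

The space $\F$ is complete by lower semicontinuity. An ultralimit of $(\|f\|_p^p+\chi_nJ_n(f))^{1/p}$ is an equivalent norm satisfying Clarkson's inequalities. So $\F$ is reflexive. Consequently $P_nf\to f$ weakly in $\F$, and $\F$ is separable.
\end{proof}

\section{Energy measures and differentials}\label{sec_diff}

From now on $\E$ is a self-similar element of $\mathfrak E$, normalized so that $\chi_n=\rho^n$. By reflexivity, if $f_k\to f$ in $L^p$ with bounded energies, then $f_k\to f$ weakly in $\F$. In that case
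\begin{equation}\label{eq_lsc}
\Gamma(f)(A)\le\liminf_k\Gamma(f_k)(A)\quad\text{for every Borel set }A.
\end{equation}
Put $g^\sharp=g-(g-g\circ r)1_{\{x_1\le1/2\}}$. This is the even extension of the right half of $g$. By \eqref{eq_half} and density, $g\mapsto g^\sharp$ is bounded on $\F$.

\begin{lemma}\label{lem_faces}
Energy measures vanish on the faces of all cells. Hence $\Gamma(f)|_{K_w}=\rho^{|w|}(F_w)_*\Gamma(f\circ F_w)$.
\end{lemma}

\begin{proof}
By construction, $\Gamma$ is $\cG$-equivariant and $\Gamma(f)=\rho^n\sum_{w\in W_n}(F_w)_*\Gamma(f\circ F_w)$. So it suffices to prove $\Gamma(f)(L_0)=0$ for $f\in\cC$. Define $f_n$ by replacing $f\circ F_w$ with $(f\circ F_w)^\sharp$ on each level-$n$ cell meeting $L_0$. Then $f_n$ is continuous, $\E(f_n)\lesssim\E(f)$, and $f_n\to f$ uniformly. Moreover, $\Gamma(f_n)(L_0)\le\Gamma(f)(L_{l^{-n}})\to0$. Apply \eqref{eq_lsc}.
\end{proof}

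If $|g(x)-g(y)|\le\sum_{i=1}^k|f_i(x)-f_i(y)|$ on a cell $Q$, then \eqref{eq_J} gives
\begin{equation}\label{eq_contr}
\Gamma(g)(Q)\lesssim k^{p-1}\sum_i\Gamma(f_i)(Q).
\end{equation}

We define cotangent spaces as in \cite[Section 7]{Yan26}. Take a countable dense $\mathbb Q$-subspace $\mathcal D\subseteq\cC$. Let $\mu$ be a finite measure which is a positive weighted sum of the measures $\Gamma(f)$, $f\in\mathcal D$. For $\mu$-a.e.\ $x$, the map $f\mapsto(\frac{\mathrm d\Gamma(f)}{\mathrm d\mu}(x))^{1/p}$ is a seminorm on $\mathcal D$. Let $(V_x,|\cdot|)$ be the completion of the quotient by its kernel, and let $df(x)$ be the class of $f$. By density, $d$ extends linearly to $\F$, and $\Gamma(f)=|df|^p\mu$. The \emph{index} is $\operatorname{ess\,sup}_x\dim V_x$.

\begin{lemma}\label{lem_calc}
\begin{enumerate}[label=(\alph*)]
\item The inclusion $\cC\to L^0(\mu)$ extends to a continuous linear map $f\mapsto\widetilde f$ on $\F$.
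\item If $f\in\F^k$ and $\psi\in C^1(\R^k)$ has bounded gradient, then $d\psi(f)=\sum_i\partial_i\psi(\widetilde f)\,df_i$.
\item $df=0$ $\mu$-a.e.\ on $\{\widetilde f=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For continuous $f$, apply \eqref{eq_contr} on each level-$n$ cell $Q$ to $\psi(f)-\sum_i\partial_i\psi(f(x_Q))f_i$, where $x_Q\in Q$. Summing over $Q$ and letting $n\to+\infty$ proves (b) in this case.

Let $f_k\in\cC$ tend to $0$ in $\F$, and let $g\in\cC$. For (a), it suffices to show that $a_k=|f_k|\wedge1$ satisfies $\int a_k\dd\Gamma(g)\to0$. Suppose that these integrals exceed $\varepsilon>0$ along a subsequence. Since $a_kg\to0$ weakly, Mazur's lemma gives convex combinations $b_k$ of this subsequence with $b_k\to0$ and $b_kg\to0$ in $\F$. Then $b_k\,dg=d(b_kg)-g\,db_k\to0$ in $L^p(\mu)$, a contradiction.

Now (b) follows in general by approximation. For (c), take $\psi\in C^1_c(\R)$ with $\psi'(0)=1$. As $\varepsilon\downarrow0$, the functions $\varepsilon\psi(f/\varepsilon)$ tend to $0$ uniformly, and their differentials tend to $1_{\{\widetilde f=0\}}df$ in $L^p(\mu)$. Since $\F$ is complete, this limit is $0$.
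\end{proof}

Let $\psi=F_v\gamma F_w^{-1}:K_w\to K_v$, where $\gamma\in\cG$. By folding, each $f\in\cC$ has a partner $g\in\cC$ with $g=f\circ\psi$ on $K_w$. By Lemma \ref{lem_faces}, $\psi$ preserves $\mu$-null sets, and $df(\psi x)\mapsto dg(x)$ defines a linear isomorphism $V_{\psi x}\to V_x$ for a.e.\ $x$. This isomorphism multiplies $|\cdot|$ by a scalar $c_\psi(x)>0$.

Consider a measurable field of norms $|\cdot|'$ on the spaces $V_x$, uniformly comparable to $|\cdot|$. We call it \emph{invariant} if these isomorphisms also multiply $|\cdot|'$ by $c_\psi(x)$ whenever $|v|=|w|$.

\begin{lemma}\label{lem_fields}
The elements of $\mathfrak E$ are exactly the functionals $\E'(f)=\int(|df|')^p\dd\mu$ on $\F$ given by invariant fields. Their energy measures are $\Gamma'(f)=(|df|')^p\mu$. If $a\E\le\E'\le b\E$, then $a\Gamma\le\Gamma'\le b\Gamma$. If the invariance holds for all $v,w$, then $\E'$ is self-similar.
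\end{lemma}

\begin{proof}
Let $\E'\in\mathfrak E$. Applying $a\E\le\E'\le b\E$ to $f\circ\theta_n$ gives $a\E_n\le\E_n'\le b\E_n$. Hence $a\Gamma\le\Gamma'\le b\Gamma$. By Proposition \ref{prop_compare}, the densities of $\Gamma'$ define a uniformly comparable field of norms. It is invariant by \ref{E4}.

Conversely, let the field be invariant. Conditions \ref{E1} and \ref{E2} follow from convexity, comparability and reflexivity. Condition \ref{E3} follows from the chain rule and lower semicontinuity. Put $\Gamma'(f)=(|df|')^p\mu$. By invariance, $\Gamma'(f\circ\gamma\circ\theta_n)(K_w)$ depends neither on $w\in W_n$ nor on $\gamma\in\cG$. So $\E_n'$ is $\cG$-invariant and $\E_n'(f\circ F_w)=\Gamma'(f)(K_w)$ for $f\in\cC$. This proves \ref{E4} on $\cC$, and comparability with $\E$ proves it on $C(K)\setminus\cC$. The last assertion follows by taking $\psi=F_v$.
\end{proof}

\section{Harmonic functions and blowups}\label{sec_harm}

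Let $\Omega$ be a bounded open box with vertices in $l^{-n}\mathbb Z^D$, and let $U$ be the union of the level-$n$ cells in $\overline\Omega$. After dilation by $l^n$ and a translation, $U$ is a finite union of integer translates of $K$. We call it a \emph{patch}, and we count its cells in the new scale.

Define $m$, $d$ and $\Gamma$ on $U$ cell by cell, and put $\E_U(f)=\Gamma(f)(U)$. Let $\F(U)$ be the closure of the continuous functions of finite energy. The operators $P_n$, formed with the cells of $U$, still satisfy \eqref{eq_P}. So \eqref{eq_J} and the calculus of Section \ref{sec_diff} hold on $U$. By \eqref{eq_PI}, bounded subsets of $\F(U)$ are precompact in $L^p$.

Let $\F_c(U)$ consist of the elements of $\F(U)$ which vanish outside a compact subset of $\Omega$. The operators $P_n$ show that continuous functions are dense in $\F_c(U)$, and that its elements extend by zero to elements of $\F$. Put
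$$\delta(f;U)=\sup_{g\in\F_c(U)}\big(\E_U(f)-\E_U(f+g)\big).$$
We call $f$ \emph{harmonic} if $\delta(f;U)=0$. A \emph{grid box} of level $n$ is a product of closed intervals whose finite endpoints lie in $l^{-n}\mathbb Z$. Distances are measured in the sup norm.

The next lemma is a cubical version of the Whitney blending of Eriksson-Bique \cite{EB26}.

\begin{lemma}\label{lem_cut}
Let $B$ be a grid box of level $n$, with collar $Z=\{x:\operatorname{dist}(x,\partial B)\le2l^{-n}\}$. For $g\in\F(U)$ there is $G\in\F(U)$ such that $G=g$ on $B$, $G=0$ outside $B\cup Z$, and
$$\Gamma(G)(U\setminus B)\lesssim\Gamma(g)(Z)+(N\rho)^n\int_Z|g|^p\dd m.$$
\end{lemma}

\begin{proof}
Let $B_j$ be the closed $l^{-j}$-neighborhood of $B$. Let $\varphi_j$ be the level-$(j+1)$ interpolant of $1_{B_{j+1}}$. It equals $1$ on $B_{j+1}$ and $0$ outside $B_j$. Put $g_j=P_{j+3}g$ and
$$G_k=\varphi_ng_n+\sum_{j=n+1}^k\varphi_j(g_j-g_{j-1}).$$
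Then $G_k=g_k$ on $B_{k+1}$, and $G_k=g_{j-1}+\varphi_j(g_j-g_{j-1})$ on $B_j\setminus B_{j+1}$ for $n<j\le k$.

Let $Q$ be a level-$(j+1)$ cell in the closure of $B_j\setminus B_{j+1}$, and let $Q^+$ be its $l^{-j-2}$-neighborhood. By \eqref{eq_nb} and \eqref{eq_P},
$$\Gamma(g_{j-1})(Q)+\Gamma(g_j)(Q)+\rho^j\sup_Q|g_j-g_{j-1}|^p\lesssim\Gamma(g)(Q^+).$$
Since $\Gamma(\varphi_j)(Q)\lesssim\rho^j$, the chain rule gives $\Gamma(G_k)(Q)\lesssim\Gamma(g)(Q^+)$. The sets $Q^+$ lie in $Z$ and have bounded overlap as $Q$ and $j$ vary.

On $B_n\setminus B_{n+1}$ we have $G_k=\varphi_ng_n$, and we use $\sup_Q|g_n|^p\lesssim N^n\int_{Q^+}|g|^p\dd m$ instead. Finally, $\Gamma(g_k)(B_{k+1}\setminus B)\lesssim\Gamma(g)(Z)$ and $\E_U(g_k)\lesssim\E_U(g)$. The functions $G_k$ converge in $L^p$, and by \eqref{eq_lsc} their limit has the required properties.
\end{proof}

\begin{lemma}\label{lem_compact}
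Let $f_k$ be bounded in $\F(U)$, with $\delta(f_k;U)\to0$. Then a subsequence converges in $L^p$ to a harmonic function $f$, and along it $\Gamma(f_k)(B)\to\Gamma(f)(B)$ for every grid box $B\subseteq\Omega$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $f_k\to f$ in $L^p$. Let $g\in\F_c(U)$ vanish outside $B$, and let $B''\subseteq\Omega$ be a grid box containing $B$ in its interior. Given $M$, choose $M$ nested grid boxes between $B$ and $B''$, of a common high level, with disjoint collars in $B''\setminus B$. For each $k$, one of these boxes, say $B'$, has a collar of $(\Gamma(f_k)+\Gamma(f))$-measure $O(1/M)$.

Apply Lemma \ref{lem_cut} to $f+g-f_k$ and $B'$. Comparing $f_k$ with $f_k+G$ gives
$$\Gamma(f_k)(B')\le\Gamma(f+g)(B')+O(1/M)+o(1)\qquad(k\to+\infty).$$
Let $k\to+\infty$, then $M\to+\infty$, and then $B''\downarrow B$. Together with \eqref{eq_lsc}, this yields
$$\Gamma(f)(B)\le\liminf_k\Gamma(f_k)(B)\le\limsup_k\Gamma(f_k)(B)\le\Gamma(f+g)(B).$$
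Taking $g=0$ proves convergence, and general $g$ proves harmonicity.
\end{proof}

The following blowup combines the method of \cite{Hin13,Yan26} with asymptotic harmonicity, as in \cite{Che99,CM26}.

\begin{proposition}\label{prop_blow}
Suppose that the index is at least $k$. Then there exist a patch $U\supseteq K$ with $\Omega=(-1,2)^D$, a map $h\in\F(U)^k$, a norm $|\cdot|_*$ on $\R^k$, and a measure $\Lambda$, such that each $v\cdot h$ is harmonic and
$$\Gamma(v\cdot h)=|v|_*^p\Lambda\quad(v\in\R^k),\qquad\Lambda(K)=1,\qquad\Lambda(U)\le2\cdot3^D.$$
If $\E$ is Hilbertian, then $|\cdot|_*$ comes from an inner product.
\end{proposition}

\begin{proof}
For a level-$n$ cell $Q$, let $Q^*$ be the union of the level-$n$ cells touching it. We regard $Q^*$ as a patch, for the moment without rescaling. We first claim that, for $g\in\F$,
\begin{equation}\label{eq_deficit}
\sum_{Q\text{ of level }n}\delta(g;Q^*)\to0.
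\end{equation}
Split the cells into $3^D$ classes so that the open boxes of the $Q^*$ in each class are disjoint. In one class, choose $g_Q\in\F_c(Q^*)$ which lowers the energy of $g$ by at least $\delta(g;Q^*)/2$. Then $\E(g_Q)\le2^p\Gamma(g)(Q^*)$. For $n\ge2$, $g_Q$ vanishes on a cell sharing a face with $Q^*$. So \eqref{eq_nb} and \eqref{eq_PI} give $\|g_Q\|_p^p\lesssim(N\rho)^{-n}\E(g_Q)$. Hence $g+\sum_Qg_Q\to g$ in $L^p$, and lower semicontinuity proves \eqref{eq_deficit}.

Choose $f\in\cC^k$ whose differentials are linearly independent on a set of positive measure. Put
$$\Lambda_f=\sum_i\Gamma(f_i),\qquad\Theta_x(v)=\frac{|\sum_iv_i\,df_i(x)|^p}{\sum_i|df_i(x)|^p}.$$
By Lusin's theorem, there is a compact set $A$ with $\Lambda_f(A)>0$ on which $x\mapsto\Theta_x\in C(\mathbb S^{k-1})$ is continuous and $\Theta_x>0$. Let $(v_j)$ be dense in $\mathbb S^{k-1}$ and contain the coordinate vectors. Define
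$$e(Q)=\Lambda_f(Q^*\setminus A)+\sum_j2^{-j}\delta(v_j\cdot f;Q^*).$$
Summing over the level-$n$ cells which meet $A$, and using \eqref{eq_deficit},
$$\sum\Lambda_f(Q)\ge\Lambda_f(A),\qquad\sum\Lambda_f(Q^*)\le3^D\Lambda_f(A)+o(1),\qquad\sum e(Q)=o(1).$$
So there are level-$n$ cells $Q_n=K_{w^{(n)}}$ meeting $A$ such that
$$0<\Lambda_f(Q_n^*)\le2\cdot3^D\Lambda_f(Q_n),\qquad e(Q_n)=o(\Lambda_f(Q_n)).$$
Along a subsequence, $Q_n$ tends to a point $x\in A$, and $U=F_{w^{(n)}}^{-1}(Q_n^*)$ does not depend on $n$. Put
$$h^{(n)}=\big(\rho^n/\Lambda_f(Q_n)\big)^{1/p}(f-f_{Q_n})\circ F_{w^{(n)}}.$$
These maps are bounded in $\F(U)^k$, and $\delta(v_j\cdot h^{(n)};U)\to0$ for each $j$. Also $\Gamma(v_j\cdot h^{(n)})-\Theta_x(v_j)\Lambda_{h^{(n)}}\to0$ in total variation. Lemma \ref{lem_compact} gives a limit $h$ with the stated properties for $v=v_j$, where $|\cdot|_*=\Theta_x^{1/p}$ and $\Lambda=\Lambda_h$. They extend to all $v$ by continuity.
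\end{proof}

\begin{proposition}\label{prop_john}
The index is finite, and $\mathfrak E$ has a self-similar Hilbertian element.
\end{proposition}

\begin{proof}
Suppose that the index is infinite. For each $j$, apply Proposition \ref{prop_blow} with $k>3^DN^j$. Some $g_j=v\cdot h$ with $|v|_*=1$ has zero average on every level-$j$ cell of $U$. Along a subsequence, $U$ is fixed. The energies of $g_j$ are bounded, so $g_j\to0$ in $L^p$ by \eqref{eq_PI}. Lemma \ref{lem_compact} then gives $1=\Gamma(g_j)(K)\to0$, a contradiction.

Replace the norm on $V_x$ by the norm of the John ellipsoid of its unit ball; compare the renorming in \cite{Che99}. The two norms are uniformly comparable because the index is finite. The ellipsoid depends continuously on the norm and commutes with linear isomorphisms. So the new field is measurable, and it is invariant under all maps $F_v\gamma F_w^{-1}$. Apply Lemma \ref{lem_fields}.
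\end{proof}

\section{Index one}\label{sec_index}

By Lemma \ref{lem_fields}, the index is the same for all elements of $\mathfrak E$. From now on we take $\E$ to be self-similar and Hilbertian. Put $\cA(\xi)=|\xi|^{p-2}\xi$. A function $f$ is harmonic on $U$ if and only if
$$\int\langle\cA(df),dg\rangle\dd\mu=0\quad\text{for all }g\in\F_c(U).$$

\begin{theorem}\label{thm_index}
Under either condition of Theorem \ref{thm_unique}, the index is one.
\end{theorem}

For $p=2$, $\E$ is the Dirichlet form of Brownian motion \cite{BBKT10}, and its index is the martingale dimension \cite[Theorem 3.4]{Hin10}. In particular, Brownian motion on the Menger sponge has martingale dimension one.

Call $h=(h_1,h_2)\in\F^2$ a \emph{conformal pair} if all $v\cdot h$ are harmonic on the patch $K$ with $\Omega=(0,1)^D$, and
$$\langle dh_1,dh_2\rangle=0,\qquad|dh_1|=|dh_2|=:\lambda\quad\mu\text{-a.e.}$$
If the index is at least two, then Proposition \ref{prop_blow} and a linear change of coordinates give a non-constant conformal pair. So Theorem \ref{thm_index} follows from Propositions \ref{prop_low} and \ref{prop_mono} below.

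\subsection{The case $pd_h<2\beta_p$}

This case follows the strategy of \cite{Hin13} and \cite[Section 5]{Yan26}, with a shorter final step.

\begin{proposition}\label{prop_low}
If $pd_h<2\beta_p$, then every conformal pair is constant.
\end{proposition}

\begin{proof}
Suppose that $\Lambda=\lambda^p\mu\ne0$. Choose a cell $K_w\subseteq(0,1)^D$ with $\Lambda(K_w)>0$. Choose a continuous $\varphi\in\F_c(K)$ with $0\le\varphi\le1$ and $\varphi=1$ on $K_w$. Put $\kappa=\widetilde h_*(\varphi^p\Lambda)$, and let $\eta_t$ be the Gaussian kernel on $\R^2$. Testing the equation for $h_i$ with $\varphi^p\eta_t(y-h)$ and using H\"older's inequality,
$$|\partial_i(\kappa*\eta_t)|\le p(\kappa*\eta_t)^{1/p'}\big((\widetilde h_*\Gamma(\varphi))*\eta_t\big)^{1/p}.$$
Thus $(\kappa*\eta_t)^{1/p}$ is bounded in $W^{1,p}(\R^2)$. By the Sobolev inequality, $\kappa$ has a density in $L^q$, where $q=2/(2-p)$ if $p<2$ and $q=2$ otherwise. Replacing $h$ by $h\circ F_w$, we may assume that $\widetilde h_*\Lambda$ has a non-zero density $\xi\in L^q(\R^2)$.

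\textbf{Case 1:} $p\ge2$. Then $\beta_p>d_h$, that is, $\rho>1$. By \eqref{eq_nb},
\begin{equation}\label{eq_Minf}
\|M_{j+1}f-M_jf\|_\infty^p\lesssim\rho^{-j}\E(f).
\end{equation}
So $\|f-f_K\|_\infty^p\lesssim\E(f)$ and $\F=\cC$. H\"older's inequality gives
$$\sum_{w\in W_n}(\operatorname{diam}h(K_w))^2\lesssim l^{n(d_h-2\beta_p/p)}\Lambda(K)^{2/p}\to0.$$
Hence $h(K)$ is Lebesgue null, which contradicts $\xi\ne0$.

\textbf{Case 2:} $p<2$. Choose $\beta\in(pd_h/2,\beta_p\wedge d_h)$ and put $\alpha=1-\beta/d_h$. Then $\alpha q<1$. We claim that
\begin{equation}\label{eq_cap}
m(\{g=1\})^\alpha\le C\E(g)\quad\text{whenever }m(\{g=0\})\ge1/2.
\end{equation}
By \eqref{eq_PI} and \eqref{eq_Minf},
$$\|M_jg\|_\infty^p\le Cl^{j(d_h-\beta)}\E(g),\qquad\|g-M_jg\|_p^p\le Cl^{-j\beta}\E(g).$$
We may assume that $\E(g)$ is small and positive. Take the largest $j$ for which the first bound is at most $2^{-p}$. Chebyshev's inequality and the second bound give \eqref{eq_cap}.

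For a square $I\subseteq\R^2$ of side $t$, take a smooth $\psi_I:\R^2\to[0,1]$ which equals $1$ on $I$, vanishes outside $3I$, and satisfies $|\nabla\psi_I|\lesssim1/t$. Then
$$\E(\psi_I(h))\lesssim t^{-p}\int_{3I}\xi\dd y\lesssim\|\xi\|_{L^q(3I)}.$$
Shrinking $I$ to a point $y$ shows that $1_{\{h=y\}}$ has zero energy. Since $h$ is not constant, $\sigma=h_*m$ has no atoms. So \eqref{eq_cap} applies to all $\psi_I(h)$ when $t$ is small. Summing over a grid of mesh $t$ gives $\sum_I\sigma(I)^{\alpha q}\le C\|\xi\|_q^q$. Therefore
$$1\le\sum_I\sigma(I)\le C\|\xi\|_q^q\max_I\sigma(I)^{1-\alpha q}\to0\qquad(t\downarrow0),$$
a contradiction.
\end{proof}

\subsection{Monotone carpets}

Assume that $K$ is monotone and $l$ is odd. Then the middle layer consists exactly of the $R$ cells which belong to complete rows.

\begin{proposition}\label{prop_mono}
Every conformal pair is constant.
\end{proposition}

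The idea is as follows. The middle plane of a cell is a bottleneck, so a flux through it requires much energy nearby (Lemma \ref{lem_strict}). A harmonic function with no flux has little energy there (Lemma \ref{lem_decay}). Near a typical point of the plane, some unit combination $v\cdot h$ has almost no flux. All unit combinations have the same energy measure, so none of them can have any flux.

\begin{lemma}\label{lem_strict}
We have $\rho R<l^{p-1}$.
\end{lemma}

\begin{proof}
Suppose not. Then $\rho R=l^{p-1}$ by Lemma \ref{lem_chi}. Take admissible $u_k$ with $\E(u_k)\to\chi_0=1$, and fix $n$. Let $\omega$ be the measure of Lemma \ref{lem_trace} for $\E$. For $w\in W_n$, put
$$\Delta_w=\int(u_k\circ F_w\circ r-u_k\circ F_w)\dd\omega.$$
Then $\E(u_k\circ F_w)\ge|\Delta_w|^p$ by \eqref{eq_omega}. There are $R^n$ complete rows of level $n$, and $\sum\Delta_w=1$ along each of them. So these rows carry energy at least $R^n\rho^nl^{n(1-p)}=1$. By strict convexity, as $k\to+\infty$,
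$$\Delta_w\to l^{-n},\qquad\E(u_k\circ F_w)\to l^{-np}$$
for the cells in complete rows, and the energy of every other cell tends to $0$. By \eqref{eq_omega}, the average of $u_k$ over a cell in a complete row is $x_1+O(l^{-n})+o(1)$, where $x$ is any point of the cell.

Some level-$1$ cell lies outside the complete rows, since otherwise symmetry would force $S=\{0,\dots,l-1\}^D$. By connectedness, there are $i\sim i'$ such that $K_i$ lies in a complete row and $K_{i'}$ does not. Their common face has an edge parallel to the $x_1$-axis. The level-$n$ cells of $K_i$ at the two ends of this edge lie in a complete row. So the averages of $u_k$ over them differ by $l^{-1}+O(l^{-n})+o(1)$. By \eqref{eq_nb}, the same holds for their mirror images in $K_{i'}$. But $\Gamma(u_k)(K_{i'})\to0$, so the latter difference is $o(1)$ by \eqref{eq_PI}. This is a contradiction for large $n$.
\end{proof}

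In the rest of this section, patches consist of one layer: $\Omega=(0,1)\times\Omega'$. They are invariant under $r$, and $f$ is \emph{even} if $f\circ r=f$. Put
$$\Pi=\{x_1=1/2\},\qquad X_j=\{|x_1-1/2|\le l^{-j}/2\}.$$
The slab $X_j$ contains $R^j$ level-$j$ cells from each unit cell. Divide its left half into $l$ strips $H_1,\dots,H_l$ of width $l^{-j-1}/2$, numbered from left to right. Each strip is half of a layer of level $j+1$.

For $s>a$, successive reflections in the boundaries of the strips carry $H_s$ to $H_a$. By monotonicity, they carry $U\cap H_s$ into $U\cap H_a$, and each point stays in its level-$j$ cell. For even $f$ and $1\le a<l$, let $f^{j,a}$ be the even function which equals $f$ to the left of $H_{a+1}$, and which equals $f$ composed with these reflections on each $H_s$, $s>a$.

If $f$ is continuous, then so is $f^{j,a}$. On each modified level-$(j+1)$ cell it has the form $g^\sharp$, where $g$ is an isometric copy of $f$ on a cell of that level. So the operation is bounded on the even elements of $\F(U)$, and
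\begin{equation}\label{eq_fold}
\Gamma(f^{j,a})(Q)\lesssim\Gamma(f)(Q)\quad\text{for every level-$j$ cell }Q.
\end{equation}

As a first consequence, \emph{energy measures vanish on $\Pi$}. For odd continuous $f$, this is Lemma \ref{lem_calc}(c). The same lemma gives $\Gamma(g^\sharp)(\Pi)=\Gamma(g)(\Pi)$. So for even continuous $f$,
$$\Gamma(f^{j,l-1})(\Pi)\le\Gamma(f)(\{x_1=1/2-l^{-j-1}\})\to0.$$
Since $f^{j,l-1}\to f$, the claim follows from \eqref{eq_lsc} and density. By self-similarity, the middle planes of all cells are null as well.

\begin{lemma}\label{lem_decay}
Let $U\supseteq K$ be a patch with $\Omega=(0,1)\times(-1,2)^{D-1}$. There is $C_1=C_1(K,p)$ such that every even harmonic $f$ satisfies
$$\Gamma(f)(K\cap X_j)\le C_1l^{-j}\E_U(f)\quad\text{for all }j\ge0.$$
\end{lemma}

\begin{proof}
Put $Y_j=\R\times[-j^2l^{-j},1+j^2l^{-j}]^{D-1}$ and $e_j=\Gamma(f)(X_j\cap Y_j)$. Let $j$ be large. Between $Y_{j+1}$ and $Y_j$ there are $\gtrsim j^2$ grid boxes of level $j$ whose collars are disjoint and lie in $Y_j$. Choose one of them, $Y$, whose collar $Z$ satisfies $\Gamma(f)(X_j\cap Z)\lesssim j^{-2}e_j$. Put $b_s=\Gamma(f)(H_s\cap Y)$.

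Fix $a<l$. The function $g=f^{j,a}-f$ vanishes outside $X_j$ and on $H_1$. By \eqref{eq_fold}, and by \eqref{eq_PI} on level-$j$ cells,
$$\Gamma(g)(Z)+(N\rho)^j\int_Z|g|^p\dd m\lesssim j^{-2}e_j.$$
Let $G$ be given by Lemma \ref{lem_cut} for $g$ and $Y$, and put $G'=(G\wedge|g|)\vee(-|g|)$. Then $G'=g$ on $Y$, and $G'$ vanishes outside $X_j\cap(Y\cup Z)$. So $G'\in\F_c(U)$. By \eqref{eq_contr}, $\Gamma(G')(U\setminus Y)\lesssim j^{-2}e_j$.

The boundaries of the strips are null, so $\Gamma(f^{j,a})(H_s\cap Y)\le b_a$ for $s>a$. Comparing $f$ with $f+G'$ therefore gives
$$b_{a+1}+\dots+b_l\le(l-a)b_a+Cj^{-2}e_j.$$
Thus the mean of $b_{a+1},\dots,b_l$ exceeds the mean of $b_a,\dots,b_l$ by at most $Cj^{-2}e_j$. Use this for $a=1,\dots,l-1$. Since $H_l$ is the left half of $X_{j+1}$, we obtain
$$e_{j+1}\le2b_l\le\frac2l\sum_{s=1}^lb_s+Cj^{-2}e_j\le\Big(\frac1l+\frac C{j^2}\Big)e_j.$$
The result follows because $\sum_jj^{-2}<+\infty$.
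\end{proof}

For harmonic $f$, define its \emph{flux} through $\Pi$ by
$$\nu_f(\varphi)=\int_{\{x_1<1/2\}}\langle\cA(df),d\varphi\rangle\dd\mu,\qquad\varphi\in\F_c(U)\cap C(U).$$

\begin{lemma}\label{lem_flux}
The functional $\nu_f$ is a locally finite signed measure on $\Omega$.
\end{lemma}

\begin{proof}
This is a form of Kato's inequality. Put
$$z=(f-f\circ r)1_{\{x_1<1/2\}}\in\F(U),\qquad\Xi=\big(\cA(df)-\cA(d(f\circ r))\big)1_{\{x_1<1/2\}}.$$
We have $\int\langle\Xi,d\varphi\rangle\dd\mu=2\nu_f(\varphi)$. Indeed, both sides depend only on the left half of $\varphi$, so we may take $\varphi$ even. The identity then follows from reflection and the harmonicity of $f$.

Let $s$ be smooth and non-decreasing, with $s=0$ on $(-\infty,0]$ and $s=1$ on $[1,+\infty)$. The functions $\varphi\,s(\pm z/\varepsilon)$ vanish on the right half. Testing the equations for $f$ and $f\circ r$ with them gives
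$$\mp\int s(\pm\widetilde z/\varepsilon)\langle\Xi,d\varphi\rangle\dd\mu=\frac1\varepsilon\int\varphi\,s'(\pm\widetilde z/\varepsilon)\langle\Xi,dz\rangle\dd\mu.$$
Since $\cA$ is monotone, the right side is non-negative for $\varphi\ge0$. Letting $\varepsilon\downarrow0$, the two functionals $\varphi\mapsto\mp\int_{\{\pm\widetilde z>0\}}\langle\Xi,d\varphi\rangle\dd\mu$ are positive, so they are Radon measures. By Lemma \ref{lem_calc}(c), $\Xi=0$ a.e.\ on $\{\widetilde z=0\}$. Hence $2\nu_f$ is a difference of these measures.
\end{proof}

For a level-$j$ cell $Q$, put
$$t_f(Q)=\rho^{j/p}\Gamma(f)(Q)^{1/p'}.$$
When a patch is dilated by $l$, both $t_f$ and $\nu_f$ are divided by $\rho$.

\begin{lemma}\label{lem_step}
There exist $j\ge1$ and $C_2>0$ such that, for every $U$ as in Lemma \ref{lem_decay} and every harmonic $f$,
$$\sum_{Q\subseteq K\cap X_j}t_f(Q)\le3^{-D}\E_U(f)^{1/p'}+C_2|\nu_f|(\Omega),$$
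where $Q$ runs over level-$j$ cells.
\end{lemma}

\begin{proof}
By H\"older's inequality, the left side is at most $(\rho R)^{j/p}\Gamma(f)(K\cap X_j)^{1/p'}$. By Lemma \ref{lem_strict}, we can fix $j\ge1$ with
\begin{equation}\label{eq_j}
(\rho R)^{j/p}(C_1l^{-j})^{1/p'}<3^{-D}.
\end{equation}
Suppose that no $C_2$ works. There are finitely many patches $U$, and each is connected through faces. So on one of them there are harmonic $f_k$ with $\E_U(f_k)=1$, $(f_k)_K=0$ and $|\nu_{f_k}|(\Omega)\to0$, for which the left side exceeds $3^{-D}$.

Let $f$ be a limit given by Lemma \ref{lem_compact}. On every grid box in $\Omega$, we have $df_k\to df$ weakly in $L^p(\mu)$, and the norms converge. The spaces $V_x$ are Euclidean, so uniform convexity gives strong convergence. Hence $\nu_f=0$.

It follows that the even extensions of both halves of $f$ are harmonic. Applying Lemma \ref{lem_decay} to them gives
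$$\lim_k\Gamma(f_k)(K\cap X_j)=\Gamma(f)(K\cap X_j)\le C_1l^{-j}.$$
This contradicts \eqref{eq_j}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_mono}]
Fix $n\ge1$. Regard $h$ as a map on the patch formed by the level-$n$ cells which meet $L_0$, so that $\Omega=(0,1)\times(0,l^n)^{D-1}$. For unit vectors $v$, we have $\cA(d(v\cdot h))=v_1\cA(dh_1)+v_2\cA(dh_2)$. So
$$\nu_{v\cdot h}=v_1\nu_{h_1}+v_2\nu_{h_2},$$
while $t=t_{v\cdot h}$ does not depend on $v$.

For $\varepsilon>0$, let $\mathcal Q_k(\varepsilon)$ be the set of level-$k$ cells in $X_k$ at distance at least $\varepsilon$ from $\R\times\partial\Omega'$. Put $T_k(\varepsilon)=\sum_{Q\in\mathcal Q_k(\varepsilon)}t(Q)$. We claim that
\begin{equation}\label{eq_T}
\lim_{k\to+\infty}T_k(\varepsilon)=0.
\end{equation}

Let $\Omega_Q$ be the open box obtained by tripling the cube of $Q$ in all directions except $x_1$. Put
$$B_k=\sum_{Q\in\mathcal Q_k(\varepsilon/2)}\min_{|v|=1}|\nu_{v\cdot h}|(\Omega_Q).$$
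Then $B_k\to0$. To see this, write $(\nu_{h_1},\nu_{h_2})=e\,|\nu|$ with $|e|=1$, using Lemma \ref{lem_flux}. For large $k$, the boxes $\Omega_Q$ lie in a fixed compact subset of $\Omega$. Approximate $e$ there in $L^1(|\nu|)$ by a continuous map $e'$. For each $Q$, choose $v$ orthogonal to a value of $e'$ on $Q$. Since the boxes have bounded overlap, $\limsup_kB_k\lesssim\|e-e'\|_{L^1(|\nu|)}$, which is arbitrarily small.

Put $\varepsilon_k=\varepsilon-2\sum_{i\ge k}l^{-i}$, and let $k$ be large. Each cell of $\mathcal Q_{k+j}(\varepsilon_{k+j})$ lies in a level-$k$ cell $Q$ whose neighbors in $X_k$ all belong to $\mathcal Q_k(\varepsilon_k)$. Apply Lemma \ref{lem_step} on $\Omega_Q$, after rescaling, to $v\cdot h$ with the minimizing $v$. The function $s\mapsto s^{1/p'}$ is subadditive, and each cell lies in at most $3^{D-1}$ of the boxes $\overline{\Omega_Q}$. Summing over $Q$ therefore gives
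$$T_{k+j}(\varepsilon_{k+j})\le\tfrac13T_k(\varepsilon_k)+C_2B_k.$$
So $T_k(\varepsilon)\le T_k(\varepsilon_k)\to0$, which is \eqref{eq_T}.

Return to $K$, and let $B=[l^{-n}/2,1-l^{-n}/2]^D$. Each face of $B$ lies in the middle plane of a boundary layer of level $n$. By symmetry, \eqref{eq_T} holds for all $2D$ of these layers. For $k\ge1$, let $\varphi_k\in\F_c(K)$ be the level-$(n+k)$ interpolant of $1_B$. It is constant on each cell $Q$ of that level whose cube misses $\partial B$. On the other cells, $\Gamma(\varphi_k)(Q)\lesssim\rho^{n+k}$. By H\"older's inequality and \eqref{eq_T} with $\varepsilon=1/3$,
$$\int\lambda^{p-1}|d\varphi_k|\dd\mu\lesssim\sum_{Q\text{ along }\partial B}t(Q)\to0.$$
Testing the equation for $h_1$ with $\varphi_k\arctan h_1$ gives
$$\int\frac{\varphi_k\lambda^p}{1+\widetilde h_1^2}\dd\mu\le\frac\pi2\int\lambda^{p-1}|d\varphi_k|\dd\mu\to0.$$
Hence $\lambda=0$ a.e.\ in the interior of $B$. Letting $n\to+\infty$ and using Lemma \ref{lem_faces}, we conclude that $h$ is constant.
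\end{proof}

\section{Proof of Theorems \ref{thm_unique} and \ref{thm_hilbert}}\label{sec_final}

As noted in \cite{Yan26}, a difference of two $p$-energies need not be convex. We therefore apply the subtraction argument of \cite{BBKT10} to quadratic forms on the spaces $V_x$.

\begin{proof}[Proof of Theorem \ref{thm_hilbert}]
Let $\E$ be the self-similar Hilbertian energy of Proposition \ref{prop_john}, and let $\E'\in\mathfrak E$ be Hilbertian. The squares $q_x$ and $q_x'$ of the corresponding norms on $V_x$ are quadratic forms. Let $c>0$ be the largest constant such that $q_x'\ge cq_x$ for a.e.\ $x$. For $\varepsilon>0$, put
$$q_x^\varepsilon=q_x'-(c-\varepsilon)q_x\ge\varepsilon q_x.$$
Then $(q^\varepsilon)^{1/2}$ is an invariant field of norms. By Lemma \ref{lem_fields}, it defines an element of $\mathfrak E$. Proposition \ref{prop_compare} and Lemma \ref{lem_fields} give $a_\varepsilon>0$ such that
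$$a_\varepsilon q_x\le q_x^\varepsilon\le C^{4/p}a_\varepsilon q_x\quad\text{for a.e.\ }x,$$
where $C$ does not depend on $\varepsilon$. The maximality of $c$ forces $a_\varepsilon\le\varepsilon$. Hence $0\le q_x'-cq_x\le C^{4/p}\varepsilon q_x$. Letting $\varepsilon\downarrow0$ gives $q'=cq$, that is, $\E'=c^{p/2}\E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
By Theorem \ref{thm_index}, $\dim V_x\le1$ for a.e.\ $x$. Every norm on a line comes from an inner product. So every element of $\mathfrak E$, including $\E^{(c)}$, is Hilbertian by Lemma \ref{lem_fields}. The result now follows from Theorem \ref{thm_hilbert}.
\end{proof}

\end{document}
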